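\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{que}{Question}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\title{Lipschitz extension and the aspect ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that extending $\ell_1$-valued Lipschitz maps from subsets of $\ell_1$
of aspect ratio $1/\ep$ can cost a factor of order $1/\ep$, which answers a
question of Andoni, Naor and Neiman. We also exhibit a pair of Banach spaces for
which this cost is unbounded but $O(\ep^{-1/2})$, which answers a question of
Mendel and Naor.
\end{abstract}
\maketitle

\section{Introduction.}
Let $M$ be a metric space and $Y$ a nonzero real Banach space. We denote by
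$e(M,Y)$ the infimum of the constants $K$ such that every $1$-Lipschitz map from a
subset $S$ of $M$ into $Y$ has a $K$-Lipschitz extension to $M$. For $0<\ep<1$, a
bounded set $S$ has \emph{aspect ratio} at most $1/\ep$ if
\[
d(s,t)\geq\ep\diam S\quad\mbox{for all distinct }s,t\in S.
\]
If only such sets $S$ are allowed, the infimum is denoted by $e_\ep(M,Y)$. A
theorem of Johnson, Lindenstrauss and Benyamini (\cite{jl}, see also \cite{jls})
states that $e_\ep(M,Y)=O(1/\ep)$ for all $M$ and $Y$. Mendel and Naor
(\cite{mn}, Theorem~1.17) showed that this is sharp for $M=\ell_2$ and a specially
constructed subspace $Y$ of $\ell_1$. For classical pairs, the lower bounds
recorded in \cite{mn} are $e_\ep(\ell_1,\ell_2)\geq c\ep^{-1/4}$ (\cite{jl}) and
$e_\ep(\ell_\infty,\ell_2)\geq c\ep^{-1/2}$ (\cite{jls}, \cite{lang}).

Two problems are stated after that theorem in \cite{mn}. The first one, due to
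Andoni, Naor and Neiman, asks whether $e_\ep(\ell_1,\ell_1)=o(1/\ep)$. They showed
that a positive answer would embed every $n$-point subset of $\ell_1$, with
bounded distortion, into a normed space of dimension $(\log n)^{O(1)}$. The example
of \cite{mn} cannot decide this, since it is now known that
$e(\ell_2,\ell_1)<\infty$ (\cite{naor2}, \cite{oai}). The second problem asks
whether there are Banach spaces $X$ and $Y$ with $e(X,Y)=\infty$ and
$e_\ep(X,Y)=o(1/\ep)$.

This note solves both problems. For the first one, we show that
\[
\frac{1}{72\,\ep}\leq e_\ep(\ell_1,Y)\leq\frac{2}{\ep}
\]
for every infinite-dimensional space $Y$ of finite cotype, and in particular for
$Y=\ell_1$ and $Y=\ell_2$. The order $1/\ep$ also holds for $e_\ep(\ell_p,\ell_q)$
whenever $1\leq p<2$ and $1\leq q<\infty$. This closes the above route to dimension
reduction, but it does not decide the embedding problem itself. For the second
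problem, we show that one can take $X=\ell_1$ and for $Y$ the quotient of
$\ell_\infty$ by a copy of $\ell_2$.

The closest earlier argument is that of K. and Y. Makarychev \cite{mm}, who proved
that $e(\ell_1,\ell_2)=\infty$ by transferring an extension problem from
$\ell_\infty$ to $\ell_1$ and averaging. An average along the kernel of a quotient
map involves arbitrarily large sets, and so it loses the aspect ratio. We avoid this
by first truncating the metric, which gives the whole space diameter one.

Section~\ref{sec2} develops this transfer. A by-product is that every
$n$-dimensional normed space has extension constants at least those of
$\ell_2^{\lceil n/2\rceil}$, up to a universal factor. The lower bounds are proved in
section~\ref{sec3}. Section~\ref{sec4} contains the example with intermediate
growth, followed by some questions.

\section{Extension and quotients}\label{sec2}

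We begin with the elementary link between $e_\ep$ and uniform approximation. Part
(ii) is the argument of \cite{jls}, and it gives $e_\ep(M,Y)\leq 2/\ep$.

\begin{lem}\label{lem:basic}
{\rm (i)} Let $K>e_\ep(M,Y)$, let $A\subset M$ have diameter at most $1$, and let
$f\colon A\to Y$ be $1$-Lipschitz. There is a $K$-Lipschitz map $F\colon M\to Y$
with $\|F-f\|\leq 2K\ep$ on $A$.

{\rm (ii)} If the mutual distances in $S\subset M$ are at least $\ep$, every map
$g\colon S\to Y$ with $\|g\|\leq\eta$ has a $2\eta/\ep$-Lipschitz extension to $M$.
\end{lem}
\begin{proof}
For (i), let $F$ extend the restriction of $f$ to a maximal subset of $A$ with
mutual distances at least $\ep$. The error is at most $(K+1)\ep\leq 2K\ep$. For
(ii), put
\[
G(x)=\sum_{s\in S}\big(1-2d(x,s)/\ep\big)_+\,g(s).
\]
Each term is $2\eta/\ep$-Lipschitz, and at most one term is nonzero at any point.
If $d(x,s)<\ep/2$ and $d(y,t)<\ep/2$ with $s\neq t$, then
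\[
\|G(x)-G(y)\|\leq\frac{2\eta}{\ep}\big(\ep-d(x,s)-d(y,t)\big)
\leq\frac{2\eta}{\ep}\,d(x,y).\qedhere
\]
\end{proof}

From now on $U$ is a finite-dimensional normed space, $W$ is a subspace of $U$, and
$Q\colon U\to U/W$ is the quotient map. Averaging Lipschitz maps along a subspace
goes back to Lindenstrauss \cite{lin}.

\begin{lem}\label{lem:mean}
Let $Y$ be a dual space, $A$ a nonempty subset of $U/W$, and $f\colon A\to Y$.
Assume that $H\colon U\to Y$ is $L$-Lipschitz and $\|H-f\circ Q\|\leq\eta$ on
$Q^{-1}(A)$. Then there is an $L$-Lipschitz map $F\colon U/W\to Y$ with
$\|F-f\|\leq\eta$ on $A$.
\end{lem}
\begin{proof}
Fix $x_0\in Q^{-1}(A)$. For $x\in U$ and $w\in W$, comparison with $H(x_0+w)$ gives
$\|H(x+w)-f(Qx_0)\|\leq L\|x-x_0\|+\eta$. Thus $w\mapsto H(x+w)$ is bounded, and it
has a weak$^*$ average $\bar H(x)$ with respect to a fixed invariant mean on the
abelian group $W$. The map $\bar H$ is $L$-Lipschitz, it is constant on the cosets of
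$W$, and it is within $\eta$ of $f\circ Q$ on $Q^{-1}(A)$. We put $F(Qx)=\bar H(x)$.
\end{proof}

Let $\rho(x,y)=\min\{\|x-y\|,1\}$ for $x,y\in U$. We say that a Banach space $X$
\emph{contains the truncation of $U$ with constant $D$} if for every finite set
$T\subset U$ there is $\phi\colon T\to X$ with
\[
\rho(x,y)/D\leq\|\phi(x)-\phi(y)\|\leq\rho(x,y)\qquad(x,y\in T).
\]

\begin{prop}\label{prop:transfer}
Assume that $X$ contains the truncation of $U$ with constant $D$, and let
$K>e_\ep(X,Y)$. Let $A\subset U/W$ be nonempty and let $f\colon A\to Y$ be
$1$-Lipschitz with $\diam f(A)\leq1$. Then there is a $DK$-Lipschitz map
$F\colon U/W\to Y^{**}$ with $\|F-f\|\leq 2DK\ep$ on $A$.
\end{prop}
\begin{proof}
The map $f\circ Q$ is $1$-Lipschitz on $Q^{-1}(A)$ for the metric $\rho$. Fix
$x_0\in Q^{-1}(A)$, let $T\subset U$ be a finite set containing $x_0$, and choose
$\phi$ as above. The set $\phi(T\cap Q^{-1}(A))$ has diameter at most $1$, and
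$D^{-1}f\circ Q\circ\phi^{-1}$ is $1$-Lipschitz on it. Let $G\colon X\to Y$ be the
approximation of this map given by Lemma~\ref{lem:basic}(i), and put
$H_T=D\,G\circ\phi$. Then $H_T\colon T\to Y$ is $DK$-Lipschitz for $\rho$, hence
for the norm of $U$, and $\|H_T-f\circ Q\|\leq2DK\ep$ on $T\cap Q^{-1}(A)$.

Since $x_0\in T$, the maps $H_T$ are uniformly bounded. Let $H\colon U\to Y^{**}$ be
their pointwise weak$^*$ limit along an ultrafilter refining the order filter of the
sets $T$. The two estimates pass to $H$, and Lemma~\ref{lem:mean} applies with
target $Y^{**}$.
\end{proof}

The embeddings that we need are of a known kind (see \cite{mn2} for truncations of
$L_1$, and \cite{mn1} for the use of stable variables). We include the proofs.

\begin{lem}\label{lem:trunc}
{\rm (i)} If $X$ contains $\ell_1^n$'s uniformly, then it contains the truncation
of every $\ell_1^N$ with constant $2$.

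{\rm (ii)} If $1\leq p<r<2$ and $X$ contains $\ell_p^n$'s uniformly, then it
contains the truncation of every $\ell_r^N$ with a constant independent of $N$.
\end{lem}
\begin{proof}
Every finite-dimensional subspace of $L_p$ embeds almost isometrically into some
$\ell_p^n$. Moreover, by James's theorem, the copies of $\ell_1^n$ in (i) can be
taken almost isometric. It therefore suffices to embed into $L_p$, with distortion
less than $2$ in case (i).

(i) Take $N$ independent Poisson processes of intensity $1/2$ on $\IR$. Let
$\nu_i(t)$ be the number of points of the $i$-th process between $0$ and $t$, and
put $\sigma(x)=\prod_i(-1)^{\nu_i(x_i)}$. Then $\sigma(x)\sigma(y)=(-1)^\nu$, where
$\nu$ is a Poisson variable of mean $\|x-y\|_1/2$. Hence
\[
\IE|\sigma(x)-\sigma(y)|=1-\IE\,\sigma(x)\sigma(y)=1-\exp(-\|x-y\|_1),
\]
which lies between $\frac35\rho(x,y)$ and $\rho(x,y)$.

(ii) Let $\theta_1,\dots,\theta_N$ be independent with
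$\IE\exp(it\theta_j)=\exp(-|t|^r)$, and put $\Phi(x)=\exp(i\sum_jx_j\theta_j)$. Then
\[
\|\Phi(x)-\Phi(y)\|_p=\psi(\|x-y\|_r),\quad\mbox{where }
\psi(t)=\|\exp(it\theta_1)-1\|_p.
\]
Since $p<r$ we have $\theta_1\in L_p$, and $\psi(t)/t\to\|\theta_1\|_p$ as $t\to0$.
The function $\psi$ is continuous and $1-\exp(-t^r)\leq\psi(t)\leq2$. So $\psi(t)$
is equivalent to $\min\{t,1\}$. Finally, complex $L_p$ is isomorphic to real $L_p$
as a real space.
\end{proof}

It follows that $\ell_1$ is the worst possible domain, and that there is a gap
below the order $1/\ep$.

\begin{thm}\label{thm:univ}
Assume that $X$ contains $\ell_1^n$'s uniformly and that $Y$ is a dual space. Then
$e_\ep(M,Y)\leq10\,e_\ep(X,Y)$ for every metric space $M$ and every $\ep$.
Moreover, either $e_\ep(X,Y)\geq1/(16\ep)$ for all $\ep$, or
$e_\ep(X,Y)=O(\ep^{-\alpha})$ for some $\alpha<1$.
\end{thm}
\begin{proof}
Let $K>e_\ep(X,Y)$. We claim that if $A\subset M$ and $f\colon A\to Y$ is
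$1$-Lipschitz with $\diam f(A)\leq1$, then some $2K$-Lipschitz map $F\colon M\to Y$
satisfies $\|F-f\|\leq4K\ep$ on $A$. If $M$ is finite, it is isometric to a subset
of some $\ell_\infty^m$, which is an isometric quotient of $\ell_1^{2^m}$. We then
use Proposition~\ref{prop:transfer}, Lemma~\ref{lem:trunc}(i) and the norm one
projection from $Y^{**}$ onto $Y$. The general case follows by a weak$^*$ limit over
the finite subsets of $M$ which contain a fixed point of $A$.

Let $S\subset M$ have aspect ratio at most $1/\ep$, and let $f\colon S\to Y$ be
$1$-Lipschitz. After rescaling, we may assume that $\diam S=1$. We apply the claim
with $A=S$, and we extend $f-F$ by Lemma~\ref{lem:basic}(ii). This gives an
extension of $f$ with constant $2K+8K$.

Now assume that $e_\delta(X,Y)<K<1/(16\delta)$ for some $\delta$ and $K$, and put
$\Lambda=1+2K$. By the claim for $\delta$ and rescaling, every $\lambda$-Lipschitz
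map $g\colon S\to Y$ with $\|g\|\leq b$ is within $b/2$ of a $2K\lambda$-Lipschitz
map defined on $M$. We start from $f$, translated so that $\|f\|\leq1$, and apply
this to the successive remainders. After $k$ steps, $f$ is within $2^{-k}$ of a
$(\Lambda^k-1)$-Lipschitz map on $M$. By Lemma~\ref{lem:basic}(ii),
$e_\ep(M,Y)\leq\Lambda^k+2^{1-k}/\ep$. The least $k$ with $(2\Lambda)^k\geq1/\ep$
gives $e_\ep(M,Y)\leq3\Lambda\ep^{-\alpha}$, where
$\alpha=\log\Lambda/\log(2\Lambda)$.
\end{proof}

Lemma~\ref{lem:mean} has a finite-dimensional consequence, which is not needed
later. Naor (\cite{naor1}, Theorem~1) proved that $\sup_Ye(X,Y)\geq n^a$ for every
$n$-dimensional normed space $X$, for some universal $a>0$. The next statement shows
that every exponent which is valid for Euclidean spaces is valid for all normed
spaces.

\begin{cor}\label{cor:qs}
There is $c>0$ such that
$e(X,Y)\geq c\,e(\ell_2^{\lceil n/2\rceil},Y)$ for every $n$-dimensional normed
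space $X$ and every dual space $Y$. In particular
$\sup_Ye(X,Y)\geq c'n^{1/4}$ for a universal $c'>0$.
\end{cor}
\begin{proof}
The constant $e(X,Y)$ does not increase when $X$ is replaced by a subspace. The same
holds for quotients: we extend $f\circ Q$ and use Lemma~\ref{lem:mean} with
$\eta=0$. By Milman's theorem \cite{mil}, $X$ has a quotient of a subspace of
dimension $\lceil n/2\rceil$ whose distance to Euclidean space is bounded by a
universal constant. This proves the first assertion. The second one follows since
$e(\ell_2^k,Y_k)\geq c''k^{1/4}$ for some finite-dimensional space $Y_k$
(\cite{mn}, Theorem~1.17).
\end{proof}

\section{Pairs with extremal growth}\label{sec3}

We write $|\cdot|$ for the Euclidean norm and $\gamma$ for a standard Gaussian
vector in $\ell_2^n$. We first prove a criterion which involves only linear
operators.

\begin{prop}\label{prop:crit}
Let $Y$ be infinite-dimensional. Assume that for every $n$ we are given a space
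$U_n$ whose truncation is contained in $X$ with constant $D$, a quotient $Z_n$ of
$U_n$, and a linear map $J_n\colon\ell_2^n\to Z_n$ with $\|J_nx\|\geq|x|$ for all
$x$. Put
\[
a_n=\sup\big\{\IE\|RJ_n\gamma\|~;~R\colon Z_n\to Y^{**}\mbox{ linear},~\|R\|\leq1\big\}.
\]
If $a_n=o(\sqrt n)$, then $e_\ep(X,Y)\geq1/(36D\ep)$ for all $\ep$.
\end{prop}
\begin{proof}
Let $K>e_\ep(X,Y)$. Dvoretzky's theorem gives a linear map $T\colon\ell_2^n\to Y$
with $|x|/2\leq\|Tx\|\leq|x|$. Put $f(J_nx)=Tx$ for $|x|\leq1/2$. This map is
$1$-Lipschitz and its range has diameter at most $1$. We apply
Proposition~\ref{prop:transfer}, and we convolve the resulting map with a smooth
probability density supported in the $\ep$-ball of $Z_n$. We obtain a $C^1$ map
$F\colon Z_n\to Y^{**}$ with $\|F'\|\leq DK$ everywhere and
\begin{equation}\label{eq:close}
\|F(J_nx)-Tx\|\leq3DK\ep\qquad(|x|\leq1/2).
\end{equation}

Let $g$ and $h$ be independent copies of $\gamma/(4\sqrt n)$. We use the rotation
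argument of Maurey and Pisier \cite{pis}. For $0\leq t\leq\pi/2$, the vector
$g_t=g\cos t+h\sin t$ and its derivative $\dot g_t$ are again independent copies of
$\gamma/(4\sqrt n)$. Conditioning on $g_t$, we get
\[
\IE\|F(J_ng)-F(J_nh)\|\leq\int_0^{\pi/2}\IE\|F'(J_ng_t)J_n\dot g_t\|\,dt
\leq\frac{\pi DKa_n}{8\sqrt n},
\]
and this tends to $0$ as $n\to\infty$.

On the other hand, $|g|$ and $|h|$ tend to $1/4$ in probability, and $|g-h|$ tends
to $\sqrt2/4>1/3$. By \eqref{eq:close}, with probability tending to $1$,
\[
\|F(J_ng)-F(J_nh)\|\geq\tfrac16-6DK\ep.
\]
Therefore $K\geq1/(36D\ep)$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $Y$ be an infinite-dimensional Banach space.

{\rm (i)} If $X$ contains $\ell_1^n$'s uniformly and $Y$ has finite cotype, then
$e_\ep(X,Y)\geq1/(72\ep)$ for all $\ep$.

{\rm (ii)} If $X$ contains $\ell_p^n$'s uniformly for some $1\leq p<2$ and $Y$ is a
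subspace of a Banach lattice of finite cotype, then there is $c>0$ such that
$e_\ep(X,Y)\geq c/\ep$ for all $\ep$.
\end{thm}
\begin{proof}
In both cases we check the assumptions of Proposition~\ref{prop:crit}. Recall that
finite cotype passes to the bidual, by local reflexivity.

(i) Let $u_1,\dots,u_m$ be a $1/2$-net of the unit sphere of $\ell_2^n$. We take
\[
U_n=\ell_1^{2^m},\qquad Z_n=\ell_\infty^m,\qquad J_nx=(2\langle x,u_j\rangle)_{j\leq m}.
\]
Then $\|J_nx\|\geq|x|$, and $D=2$ by Lemma~\ref{lem:trunc}(i). By a theorem of
Maurey (\cite{djt}, Theorem~11.14), there are $r<\infty$ and $C$, depending only on
$Y$, such that every operator $R$ from a $C(K)$-space into $Y^{**}$ is $r$-summing
with $\pi_r(R)\leq C\|R\|$. If $R\colon\ell_\infty^m\to Y^{**}$ has norm at most
$1$, Pietsch's theorem gives probability weights $\mu_j$ such that
$\|Rz\|^r\leq C^r\sum_j\mu_j|z_j|^r$ for all $z$. Each
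$\langle\gamma,u_j\rangle$ is a standard Gaussian variable. Hence
$a_n\leq2C(\IE|\gamma_1|^r)^{1/r}$, and $(a_n)$ is bounded.

(ii) Fix $r\in(p,2)$ and let $N=3n$. By Kashin's theorem (\cite{kas}, see also
\cite{pis2}, Chapter~6), there is a universal $\kappa>0$ such that a random
$2n$-dimensional subspace of $\IR^N$ satisfies
\begin{equation}\label{eq:kashin}
\|x\|_1\geq\kappa\sqrt N\,|x|\quad\mbox{for all $x$ in the subspace}
\end{equation}
with probability greater than $1/2$. So there is an orthogonal decomposition
$\IR^N=E\oplus W\oplus E'$ into $n$-dimensional subspaces such that
\eqref{eq:kashin} holds both on $E\oplus W$ and on $W^\perp=E\oplus E'$.

Let $U_n$ be $\IR^N$ with the norm $\|x\|=N^{1/2-1/r}\|x\|_r$. It is isometric to
$\ell_r^N$, so Lemma~\ref{lem:trunc}(ii) applies. Let $Z_n=U_n/W$. For $x\in E$ and
$w\in W$ we have
\[
\|x+w\|\geq N^{-1/2}\|x+w\|_1\geq\kappa|x+w|\geq\kappa|x|.
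\]
We may therefore identify $E$ with $\ell_2^n$ and take $J_n=\kappa^{-1}Q|_E$.

The space $Y^{**}$ is a subspace of a Banach lattice $V$ of finite cotype. Such a
lattice satisfies the Maurey--Khintchine inequality (\cite{lt}, sections 1.d and
1.f): there is $C$ such that, for independent standard Gaussian variables
$\gamma_i$,
\begin{equation}\label{eq:mk}
\IE\Big\|\sum_i\gamma_iy_i\Big\|\leq C\Big\|\Big(\sum_i|y_i|^2\Big)^{1/2}\Big\|
\qquad(y_i\in V).
\end{equation}
Let $R\colon Z_n\to Y^{**}$ have norm at most $1$, and put $y_i=RQe_i$, where
$(e_i)$ is the canonical basis of $\IR^N$. Then $\|y_i\|\leq N^{1/2-1/r}$, and
$\sum_iw_iy_i=0$ for all $w\in W$. By Kakutani's theorem, the ideal of $V$ generated
by the $y_i$ is lattice isomorphic to a space $C(\Omega)$. For every
$\omega\in\Omega$, the vector $(y_i(\omega))_i$ lies in $W^\perp$. Thus
\eqref{eq:kashin} gives the lattice inequality
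\[
\Big(\sum_i|y_i|^2\Big)^{1/2}\leq\frac1{\kappa\sqrt N}\sum_i|y_i|.
\]
A standard Gaussian vector of $\IR^N$ is the sum of one of $E$ and of an independent
centered vector. By Jensen's inequality and \eqref{eq:mk},
\[
\IE\|RJ_n\gamma\|\leq\frac1\kappa\,\IE\Big\|\sum_{i\leq N}\gamma_iy_i\Big\|
\leq\frac{C}{\kappa^2}\,N^{1-1/r}.
\]
Since $r<2$, we conclude that $a_n=o(\sqrt n)$.
\end{proof}

In particular, the question of Andoni, Naor and Neiman has a negative answer.

\begin{cor}\label{cor:ann}
For all $\ep$ we have $1/(72\ep)\leq e_\ep(\ell_1,\ell_1)\leq2/\ep$. More generally,
$e_\ep(\ell_p,\ell_q)$ has order $1/\ep$ whenever $p\in[1,2)\cup\{\infty\}$ and
$1\leq q<\infty$.
\end{cor}

\section{A pair with intermediate growth}\label{sec4}

We now show that the second alternative of Theorem~\ref{thm:univ} can occur with
$e_\ep(X,Y)$ unbounded. By Theorem~\ref{thm:main}, the target cannot have finite
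cotype. Let $W$ be a subspace of $\ell_\infty$ isometric to $\ell_2$, let
$Y_0=\ell_\infty/W$, and let $Q\colon\ell_\infty\to Y_0$ be the quotient map. Since
$W$ is reflexive, it is weak$^*$ closed. Hence $Y_0$ is the dual of a subspace $V_0$
of $\ell_1$, and every $y\in Y_0$ has a lift of norm $\|y\|$.

We use a uniformly continuous section of $Q$, in the spirit of Kalton's work
\cite{kal}. It comes from the classical H\"older continuity of Chebyshev centers in
Hilbert space.

\begin{lem}\label{lem:section}
There is a map $s$ from the unit ball of $Y_0$ into $\ell_\infty$ such that
$Qs(y)=y$ and $\|s(y)-s(y')\|\leq13\|y-y'\|^{1/2}$.
\end{lem}
\begin{proof}
The fiber $Q^{-1}(y)$ is an affine Hilbert space. Put
\[
A(y)=\{u\in Q^{-1}(y)~;~\|u\|\leq2\},\qquad R_y(z)=\sup_{u\in A(y)}\|u-z\|.
\]
On the fiber, $R_y^2$ is the sum of a squared Hilbertian distance to a point and of
a continuous convex function. So it has a unique minimizer $s(y)$, and with
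$r(y)=R_y(s(y))\leq4$ we have
\begin{equation}\label{eq:center}
\|z-s(y)\|^2\leq R_y(z)^2-r(y)^2\qquad(z\in Q^{-1}(y)).
\end{equation}

Let $d=\|y-y'\|\leq2$. Choose a lift $v$ of $y'-y$ of norm $d$, and a lift $u_0$ of
$y'$ of norm at most $1$. If $u\in A(y)$, then $u'=(u+v+du_0)/(1+d)$ belongs to
$A(y')$, and
\[
\|u'-(u+v)\|=\frac{d}{1+d}\|u_0-u-v\|\leq3d.
\]
By symmetry, the Hausdorff distance between $A(y)+v$ and $A(y')$ is at most $3d$.
It follows that $r(y)\leq r(y')+3d$, and that
\[
R_{y'}(s(y)+v)\leq r(y)+3d\leq r(y')+6d.
\]
Now \eqref{eq:center} gives $\|s(y)+v-s(y')\|^2\leq48d+36d^2\leq120d$. Hence
$\|s(y)-s(y')\|\leq11\sqrt d+d\leq13\sqrt d$.
\end{proof}

\begin{thm}\label{thm:inter}
For every metric space $M$ we have $e_\ep(M,Y_0)\leq13\ep^{-1/2}$. On the other
hand, $e_\ep(\ell_1,Y_0)\to\infty$ as $\ep\to0$, and so $e(\ell_1,Y_0)=\infty$.
\end{thm}
\begin{proof}
Let $S\subset M$ have aspect ratio at most $1/\ep$, and let $f\colon S\to Y_0$ be
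$1$-Lipschitz. We may assume that $\diam S=1$ and that $f$ maps into the unit ball.
By Lemma~\ref{lem:section}, the map $s\circ f$ is $13\ep^{-1/2}$-Lipschitz on $S$.
It extends coordinatewise to a map from $M$ into $\ell_\infty$ with the same
constant. Composing with $Q$ gives the required extension of $f$.

The quantity $e_\ep(\ell_1,Y_0)$ is monotone in $\ep$. Assume that it is bounded,
and embed $Y_0$ isometrically into some $\ell_\infty(\Gamma)$. By
Theorem~\ref{thm:univ}, the identity maps of the finite subsets of $Y_0$ containing
$0$ extend to uniformly Lipschitz maps from $\ell_\infty(\Gamma)$ into $Y_0$. A
weak$^*$ limit of these maps is a Lipschitz retraction onto $Y_0$. By
Lindenstrauss's theorem (\cite{lin}, see \cite{bl}, Chapter~7), a subspace which is
a Lipschitz retract and is complemented in its bidual is linearly complemented. Thus
$Y_0$ is an injective Banach space.

It remains to see that this is false. By \cite{elp}, there is a Banach space $Z$
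with an uncomplemented subspace $H$ such that $H$ and $Z/H$ are isomorphic to
$\ell_2$. Let $\pi\colon Z\to Z/H$ be the quotient map. Choose an isomorphism
$j\colon H\to W$ and extend it to an operator $\tilde\jmath\colon Z\to\ell_\infty$.
Then $Q\tilde\jmath=T\pi$ for some operator $T\colon Z/H\to Y_0$. We embed $Z/H$
isomorphically into $L_1$. If $Y_0$ is injective, then $T$ extends to $L_1$.

Every operator from $L_1$ into $Y_0$ lifts to $\ell_\infty$. Indeed, such an operator
is a functional on $L_1(V_0)$, and this functional extends to $L_1(\ell_1)$. Hence
$T=Q\tilde T$ for some operator $\tilde T\colon Z/H\to\ell_\infty$. Now
$\tilde\jmath-\tilde T\pi$ takes its values in $W$ and agrees with $j$ on $H$. So
$j^{-1}(\tilde\jmath-\tilde T\pi)$ is a projection from $Z$ onto $H$, which is a
contradiction.
\end{proof}

These results do not describe all the pairs with $e_\ep(X,Y)=o(1/\ep)$. We end with
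three questions in that direction.

\begin{que}
What is the order of $e_\ep(\ell_1,Y_0)$? More generally, which exponents can occur
in the second alternative of Theorem~\ref{thm:univ}?
\end{que}

\begin{que}
Does $e_\ep(X,Y)=o(1/\ep)$ imply $e_\ep(X,Y)=O(\ep^{-\alpha})$ for some $\alpha<1$,
for arbitrary Banach spaces $X$ and $Y$?
\end{que}

\begin{que}
Let $1<p<2$. Does $e_\ep(\ell_p,Y)$ have order $1/\ep$ for every
infinite-dimensional space $Y$ of finite cotype? The proof of
Theorem~\ref{thm:main}(ii) uses the lattice structure to apply \eqref{eq:kashin}
pointwise.
\end{que}

\end{document}
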